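\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}_\Lambda}
\newcommand{\AL}{\mathcal{A}_\Lambda^{-\infty}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Closed ideals in Korenblum type spaces and H\"ormander algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use an obstacle problem to describe all closed ideals of the H\"ormander algebra $A_p$, for every plane domain and every weight $p$. Each ideal is given by its zeros and by one singular inner factor on a suitable open subset. For entire functions of lower order $\rho$ this factor depends on at most $\rho$ real parameters, and the bound is sharp. In Korenblum type spaces it is a measure on the circle, which extends Korenblum's Beurling-type theorem to all doubling majorants of at least logarithmic growth.
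\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a domain in $\CC$ and let $X$ be a topological algebra of analytic functions on $\Omega$. We write $Z_f(\lambda)$ for the order of vanishing of $f$ at $\lambda$, and $Z_I=\min_{f\in I}Z_f$ for an ideal $I$. A closed ideal is \emph{local} if it contains every $g\in X$ with $Z_g\ge Z_I$. Two classical theorems show what can happen. In 1947 Schwartz \cite{Sch} proved that all closed ideals are local in the algebra of entire functions of exponential type. In 1977 Korenblum \cite{K2} proved an analogue of Beurling's theorem for functions of polynomial growth in the unit disk $\DD$: a closed ideal is determined by its zeros and by a singular measure living on Carleson subsets of the circle $\TT$. We look for the theorem that holds under an arbitrary growth restriction.

A \emph{weight} is a continuous subharmonic function $p\ge1$ on $\Omega$ satisfying H\"ormander's conditions \cite{H67}: for some constant $K$,
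\begin{itemize}
\item $\log(1+|z|)\le Kp(z)$;
\item if $z\in\Omega$ and $|\zeta-z|\le e^{-Kp(z)}$, then $\zeta\in\Omega$ and $p(\zeta)\le Kp(z)$.
\end{itemize}
In particular, the sets $\{p\le t\}$ are compact. The \emph{H\"ormander algebra} of $p$ is
$$
A_p=\bigcup_{c>0}A_p^c,\qquad A_p^c=\bigl\{f\in\mathrm{Hol}(\Omega):\|f\|_c=\sup|f|e^{-cp}<\infty\bigr\},
$$
with the inductive limit topology. The inclusions between the steps are compact. Hence a set is closed if and only if it meets each step in a closed set \cite{Si}, and a sequence that is bounded in one step and converges locally uniformly converges in $A_p$. The closed ideal generated by $f$ is denoted by $[f]$. For $\Omega=\DD$ and $p(z)=\Lambda(1-|z|)$ we get the Korenblum type space $\AL$. Polynomials are dense in it, so its closed ideals are its closed $z$-invariant subspaces.

Most of the general theory gives conditions for ideals and submodules to be local; see Kelleher and Taylor \cite{KT} and Krasichkov-Ternovskii \cite{Kr}. For regular majorants $\Lambda$, Nikolskii \cite{N} found that the existence of zero-free non-cyclic functions is governed by the condition
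\begin{equation}\label{nik}
\int_0^1\sqrt{\Lambda(t)/t}\,dt<\infty,
\end{equation}
and Matsaev and Mogulskii \cite{MM} proved that ideals are local for large regular majorants. Korenblum's premeasures \cite{K1} were extended by Hanine \cite{Ha}, who described the zero-free cyclic functions for two classes of majorants with $\Lambda(t^2)\le C\Lambda(t)$. In a similar range, Limani \cite{Li} described the subspaces generated by Nevanlinna class functions. For non-radial weights, the cyclicity of the atomic singular function is studied in \cite{BEH}. We know of no earlier description of the non-local ideals for a general weight, or even for $\Lambda(t)=t^{-\alpha}$, $0<\alpha<1$.

Our main result, Theorem~\ref{main}, gives such a description. For simply connected $\Omega$ it reads as follows. \emph{To each nonzero $f\in A_p$ there corresponds an open set $D\subset\Omega$ such that $A_p$ restricts into the Smirnov class $N^+(D)$, and
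$$
\Theta\longmapsto\{g\in A_p:\ g|_D\in\Theta N^+(D)\}
$$
is a bijection from the inner divisors of $f|_D$ onto the closed ideals containing $f$.} Here everything is understood on each component of $D$, up to unimodular constants.

The paper is organized as follows. In Section 2 we define the singular part of a subharmonic function, construct $D$ from an obstacle problem, and prove an approximation theorem that replaces the one for premeasures. The envelope used there is modelled on envelopes of singularity types in pluripotential theory \cite{RW}. Invariant subspaces have also been encoded by solutions of an elliptic equation in the work of Ivrii \cite{Iv}.

In Section 3 we pass from subharmonic to analytic functions by $L^2$ estimates.

In Section 4 we prove the main theorem and its version for submodules of $A_p^d$, and we make it explicit in two cases. For entire functions of lower order $\rho$, a closed ideal is given by its zeros and at most $\rho$ real numbers (Theorem~\ref{entire}). In $\AL$, it is given by its zeros and a measure on an explicit class of sets (Theorem~\ref{radial}). Two examples close the paper. Majorants slower than $\log(1/t)$ do not give weights, and they are not treated here.

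The letter $C$ denotes constants that may change from line to line, $dA$ is area measure, $m$ is normalized length on $\TT$, and $P[\cdot]$ is the Poisson integral. For potential theory we refer to \cite{AG,Ra}.

\section{Singular parts of subharmonic functions}

All notions on an open set are taken component by component. Differences of non-negative harmonic functions form a vector lattice, with operations $\wedge$ and $\vee$. It is the direct sum of the \emph{quasi-bounded} functions (the band generated by the constants) and the \emph{singular} ones, and both projections preserve order. Restrictions of quasi-bounded functions to open subsets are quasi-bounded. We often use that a subharmonic function dominated by a Green potential is non-positive.

\begin{defi}
An open set $D\subset\Omega$ is admissible if $p$ has a quasi-bounded harmonic majorant on $D$. The least harmonic majorant of $p$ on $D$ is denoted by $H_D$.
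\end{defi}

Each component of such a set has a Green function: otherwise $H_D$ would be constant on it, and it would be bounded. Let $\cS$ be the cone of subharmonic functions $u\not\equiv-\infty$ on $\Omega$ with $u\le Cp$ for some $C>0$. On an admissible set $D$, the Riesz decomposition gives
$$
u=q_D(u)-s_D(u)-\Pi_D(u),
$$
where $q_D(u)$ is quasi-bounded, $s_D(u)\ge0$ is singular, and $\Pi_D(u)$ is a Green potential. These terms have the following properties.
\begin{enumerate}
\item[(a)] They are additive in $u$, and $s_D(p)=0$. If $u\le v$, then $q_D(u)\le q_D(v)$ and $s_D(u)\ge s_D(v)$.
\item[(b)] Let $u\le Cp$ and let $s\ge0$ be singular. Then $s\le s_D(u)$ if and only if $u+s$ has a quasi-bounded harmonic majorant, and this holds if and only if $u+s\le CH_D$.
\item[(c)] By (b), $s_D(\max(u,v))=s_D(u)\wedge s_D(v)$, and the inequality $s\le s_D(u)$ passes to almost everywhere limits of functions $u\le Cp$ with $C$ fixed.
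\item[(d)] A non-negative harmonic function on $D$ that tends to $0$ on $\Omega\cap\partial D$ is singular. Indeed, by the maximum principle its bounded harmonic minorants are at most $\varepsilon H_D$ for every $\varepsilon>0$.
\end{enumerate}
Non-negative functions on $D$ that tend to $0$ on $\Omega\cap\partial D$ are extended to $\Omega$ by zero. This preserves subharmonicity.

\begin{defi}
A tract function is a continuous subharmonic function $w\ge0$ on $\Omega$ such that $U=\{w>0\}$ is admissible and $w$ is harmonic on $U$. For $u\in\cS$ we write $w\prec u$ if $w\le s_U(u)$ on $U$.
\end{defi}

For a nonzero $g\in A_p$ we write $s_D(g)$ and $w\prec g$ in place of $s_D(\log|g|)$ and $w\prec\log|g|$. We agree that $s_D(0)=+\infty$.

\begin{lem}\label{tract}
Let $w$ be a tract function and $U=\{w>0\}$.
\begin{enumerate}
\item If $D\supset U$ is admissible, then $w\prec u$ if and only if $w\le s_D(u)$ on $D$.
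\item If $Q\ge0$ is quasi-bounded on $U$, then $(w-Q)^+\prec u$ if and only if $w\prec u$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u\le Cp$. If $w\prec u$, then $u+w\le CH_U\le CH_D$ on $U$, and so $u+w\le CH_D$ on $D$. Thus $w\le Q_1+s_D(u)+\Pi_D(u)$ with $Q_1\ge0$ quasi-bounded. Since $w$ is subharmonic, the potential may be dropped. Taking singular parts on $U$, we get $w\le s_D(u)$. The converse follows from (b). For (2), apply (1) to the tract function $(w-Q)^+$ with $D=U$, and take singular parts.
\end{proof}

We now set up the obstacle problem. Let $a_k\le b_k$, $k\ge1$, be functions in $\cS$ such that $a_k-b_k$ increases with $k$ and, near each $\lambda\in\Omega$,
$$
a_k-b_k=\ell_k(\lambda)\log|z-\lambda|+O(1)
$$
with an integer $\ell_k(\lambda)\ge0$. Put $\ell=\lim\ell_k$. Fix $c>0$ and let
\begin{equation}\label{obst}
\cV=\{v\in\cS:\ v\le cp,\ \ v+b_k\le a_k+tp\ \text{ for some }k\ge1,\ t>0\}.
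\end{equation}
We assume that $\cV\ne\emptyset$. Let $V$ be the upper semicontinuous regularization of $\sup\cV$, and let $D=\{V<-p\}$.

\begin{proposition}\label{env}
\begin{enumerate}
\item[(i)] The function $V\le cp$ is continuous with values in $[-\infty,\infty)$, and is almost everywhere the limit of an increasing sequence in $\cV$. If $\ell(\lambda)>0$, then $V(\lambda)=-\infty$. If $V(\lambda)<cp(\lambda)$, then $V-\ell(\lambda)\log|z-\lambda|$ is harmonic near $\lambda$.
\item[(ii)] The set $D$ is admissible, and $-V=H_D+s_D(V)+\Pi_D(V)$ on $D$. In particular $s_D(V)\le-V-p$, so every non-negative harmonic minorant of $s_D(V)$ is a tract function.
\item[(iii)] For every $k$ we have $s_D(V)\le s_D(a_k)-s_D(b_k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The family $\cV$ is stable under maxima, so Choquet's lemma gives the sequence. For $v\in\cV$, the function $v-\ell(\lambda)\log|z-\lambda|$ is bounded above near $\lambda$, hence subharmonic. By the maximum principle the bound is uniform in $v$, so $V(\lambda)=-\infty$ when $\ell(\lambda)>0$.

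Let $V(\lambda)<cp(\lambda)$. Choose a disk $B$ of center $\lambda$ and radius $r$ such that $\max_{\bar B}V<\min_{\bar B}cp$ and $\ell_1=0$ on $\bar B\setminus\{\lambda\}$. Replace $v\in\cV$ inside $B$ by its Poisson integral plus $\ell(\lambda)\log(|z-\lambda|/r)$. The new function is subharmonic and lies between $v$ and $cp$. It belongs to $\cV$, as one sees by increasing $k$ until $\ell_k(\lambda)=\ell(\lambda)$, and then increasing $t$. Harnack's theorem shows that $V-\ell(\lambda)\log|z-\lambda|$ is harmonic in $B$.

So, apart from isolated poles, the Riesz measure of $V$ lives on the closed set $\{V=cp\}$. The restriction of $V$ to this set is continuous, and the Evans--Vasilesco continuity principle shows that $V$ is continuous.

(ii) Let $U$ be a component of $D$. The function $V+p$ is a barrier at each point of $\Omega\cap\partial U$. Let $H_n$ be the Perron solution on $U$ with boundary values $\min(p,n)$ in $\Omega$ and $n$ at the remaining boundary points in the Riemann sphere. Since $-V>p$ is superharmonic on $U$, we have $H_n\le-V$. Thus $H=\lim H_n$ is quasi-bounded, and $w=(p-H)^+$ tends to $0$ on $\Omega\cap\partial U$.

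For $v\in\cV$ we have $v+w\le V+p<0$ on $U$, and $w\le p$. Hence $v+w\in\cV$. It follows that $V+w\le V$ almost everywhere, so $w=0$, and $D$ is admissible. Finally, $-V-H_D$ is a non-negative superharmonic function dominated by $-V-p$. By (d), its greatest harmonic minorant is singular.

(iii) By (a), the functions $\sigma_k=s_D(a_k)-s_D(b_k)$ are non-negative and decrease. Fix $j$ and put $s=s_D(V)-s_D(V)\wedge\sigma_j$. Take $v\in\cV$, with $v+b_k\le A:=a_k+tp$ and $k\ge j$. Then
$$
s_D(v)\ge s_D(V)\vee\sigma_k\ge\sigma_k+s,
$$
that is, $s_D(v+b_k)\ge s_D(A)+s$. Also $q_D(v+b_k)\le q_D(A)$. With $\Pi=\Pi_D(A)$ we obtain $v+b_k+s\le A+\Pi$ on $D$.

The function $v'=v+(s-\Pi)^+$ is therefore subharmonic on $\Omega$ and satisfies $v'+b_k\le A$. On $D$ we have $v'\le V+s_D(V)\le0$. Thus $v'\in\cV$, and
$$
v+s-\Pi\le V\le-s_D(V)\quad\text{on }D.
$$
Dropping the potential gives $v+s+s_D(V)\le0$. This holds for all $v\in\cV$, so $V+s+s_D(V)\le0$. By (b), $s=0$.
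\end{proof}

For each nonzero $f\in A_p$ fix $c>0$ with $\log|f|\le cp$. The choice $a_k=\log|f|$, $b_k=cp$ gives a function $V_f$ and an admissible set
$$
D_f=\{V_f<-p\},
$$
which contains the zeros of $f$. Since $\log|f|\in\cV$, properties (a) and (c) show that
\begin{equation}\label{same}
s_U(V_f)=s_U(f)\quad\text{for every admissible }U.
\end{equation}
The next two results say that $D_f$ detects all the singular behavior of $f$.

\begin{lem}\label{hat}
Let $D=D_f$, let $w\prec f$ be a tract function, and let $U=\{w>0\}$. Then $(w-(c+1)H_U)^+$ has a least harmonic majorant $\hat w\le s_D(f)$ on $D$. For $t>0$ and $g\in A_p$ we have $tw\prec g$ if and only if $t\hat w\le s_D(g)$.
\end{lem}

\begin{proof}
By \eqref{same} and (b), $V_f+w\le cH_U$ on $U$. Hence $(w-(c+1)H_U)^+$ vanishes outside $D$. Now apply Lemma~\ref{tract}.
\end{proof}

\begin{theo}\label{app}
Let $D=D_f$. Let $a_k,b_k$ be as in \eqref{obst}, with $a_1\ge\log|f|$, $\ell=0$, and $s_D(a_k)-s_D(b_k)\to0$. Then there is an increasing sequence $\psi_j\in\cS$ such that $\psi_j\le(c+1)p$, $\lim\psi_j\ge0$ almost everywhere, and $\psi_j+b_k\le a_k+tp$ for some $k,t$ depending on $j$.
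\end{theo}

\begin{proof}
Let $\cV'$, $V'$, $D'$ correspond to $a_k,b_k$ and to the constant $c$ chosen for $f$. The family $\cV'$ contains the family that defines $V_f$, so $D'\subset D$. Let $s$ be the tract function $s_{D'}(V')$. By Proposition~\ref{env}(iii) and (a), on $D'$ we have
$$
b_k-a_k\ge s-\Pi_{D'}(b_k)\ge s-\Pi_D(b_k).
$$
The outer inequality also holds on $D\setminus D'$. Hence on $D$
$$
s\le\bigl(q_D(b_k)-q_D(a_k)\bigr)+\bigl(s_D(a_k)-s_D(b_k)\bigr)+\Pi_D(a_k).
$$
Drop the potential and take singular parts on $D'$. This gives $s\le s_D(a_k)-s_D(b_k)$ for all $k$, so $s=0$. Since $\ell=0$, the function $V'$ is harmonic on $D'$, and therefore $V'=-H_{D'}$ there.

Let $\tilde p=H_{D'}$ on $D'$ and $\tilde p=p$ elsewhere. Then $0\le V'+\tilde p\le(c+1)p$. Successive Poisson modifications of $p$ in disks relatively compact in $D'$ give subharmonic functions $p_j\uparrow\tilde p$ with each $p_j-p$ bounded. Take $v_j\in\cV'$ increasing to $V'$ almost everywhere, and put $\psi_j=v_j+p_j$.
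\end{proof}

\section{Analytic functions of restricted growth}

We use two $L^2$ theorems for a subharmonic function $\phi$ on a plane domain. H\"ormander's theorem \cite[Theorem 2.2.1$'$]{H65} says that if $\partial\db\phi\ge\theta$, with $\theta$ continuous and positive, then $\db\gamma=\alpha$ has a solution with
\begin{equation}\label{hor}
\int|\gamma|^2e^{-\phi}\,dA\le\int|\alpha|^2\theta^{-1}e^{-\phi}\,dA,
\end{equation}
provided the right side is finite. The Ohsawa--Takegoshi theorem, in the form of \cite{O}, says that if $\phi(z_0)>-\infty$, then there is an analytic $g$ with
\begin{equation}\label{ot}
g(z_0)=1,\qquad\int|g|^2e^{-\phi}(1+|z-z_0|^2)^{-2}\,dA\le Ce^{-\phi(z_0)},
\end{equation}
where $C$ is absolute. For subharmonic $y\ge0$, the mean value inequality gives
\begin{equation}\label{mean}
y(z)\le e^{(c+2)Kp(z)}\int_\Omega ye^{-cp}\,dA.
\end{equation}
So analytic functions in $L^2(e^{-cp}dA)$ belong to $A_p$, and convergence in that norm implies convergence in $A_p$.

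The first lemma follows an argument of Taylor \cite{T}.

\begin{lem}\label{mult}
Let $\Psi_j\in\cS$ increase, with $\Psi_j\le C_0p$ and $\lim\Psi_j\ge0$ almost everywhere. Then there are $h_n\to1$ in $A_p$ and indices $j_n$ such that $\int|h_n|^2e^{-\Psi_{j_n}-Cp}\,dA<\infty$.
\end{lem}

\begin{proof}
The sets of points where the Riesz measure of $\Psi_j$ has an atom of mass at least $1$ are discrete and decrease. Their intersection is empty, since at a common point $\lambda$ we would have $\Psi_j\le\log|z-\lambda|+O(1)$ uniformly in $j$. Hence, on a given compact set, $e^{-\Psi_j}$ is integrable for large $j$.

Let $d(z)=\min\{\dist(z,\partial\Omega),(1+|z|)^{-1}\}$ and $\chi_n=\min\{1,(nd-1)^+\}$. These functions have compact support, equal $1$ on larger and larger sets, and satisfy $|\nabla\chi_n|\le2e^{Kp}$. For a fixed large $C_1$, dominated convergence, first in $j$ and then in $n$, gives $j_n$ with
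$$
\int|\db\chi_n|^2(1+|z|^2)e^{-\Psi_{j_n}-C_1p}\,dA\to0.
$$
Solve $\db\gamma_n=\db\chi_n$ by \eqref{hor}, with $\phi=\Psi_{j_n}+C_1p+\log(1+|z|^2)$ and $\theta=(1+|z|^2)^{-2}$. Then $h_n=\chi_n-\gamma_n$ has the stated integrability and tends to $1$ in $L^2(e^{-Cp}dA)$.
\end{proof}

For $j\ge1$ and $y\le x$ put
$$
\Phi_j(x,y)=x-\log\Bigl(1+\frac{x-y}{j}\Bigr).
$$
This function is convex and non-decreasing in both variables. So $\Phi_j(u,v)$ is subharmonic when $v\le u$ are subharmonic, and $\Delta\Phi_1(u,v)\ge\Delta v/(1+u-v)$ where $v$ is smooth and $u$ is continuous.

The next lemma is a variant of Skoda's division argument \cite{Sk}. Because we ask only for membership in the closure, we lose a logarithm instead of a power.

Let $F$ be a $d\times k$ matrix and $g$ a column of length $d$, with entries in $A_p$, such that $(F,g)$ has rank at most $r$ everywhere. Let $G$ and $\tilde g$ consist of their first $r$ rows. Suppose that the determinant $f$ of the first $r$ columns of $G$ is not identically zero. On $\Omega'=\{f\ne0\}$ we have $\ker F=\ker G$, and the solution of $Fx=g$ of least norm is $x=G^*(GG^*)^{-1}\tilde g$.

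\begin{lem}\label{div}
If $\int|x|^2(1+|\log|f||)^2e^{-Cp}\,dA<\infty$ for some $C$, then $g$ lies in the closure of $FA_p^{\,k}$.
\end{lem}

\begin{proof}
Let $a=\frac12\log\det GG^*$, so that $\log|f|\le a\le c_1p$ for some $c_1$. Let $R$ be the orthogonal projection onto $\ker G$, and write $x=G^*y$. From $G\,\db x=0$ we get $\db x=R(G')^*y$. Since $|x|^2=\langle GG^*y,y\rangle$,
$$
|\db x|^2\le|x|^2\operatorname{tr}\bigl[(GG^*)^{-1}G'R(G')^*\bigr]=2|x|^2\,\partial\db a .
$$
Put $\omega=1+c_1p-a$, and note that $\omega\le(1+c_1p)(1+|\log|f||)$. On $\Omega'$ take
$$
\phi=\Phi_1(c_1p,a)+C_1p+\log(1+|z|^2),\qquad\theta=\omega^{-1}\partial\db a+(1+|z|^2)^{-2}.
$$
Then $\partial\db\phi\ge\theta$ and $e^{-\phi}\ge e^{-C_2p}$. For $C_1$ large,
$$
\int_{\Omega'}|\db x|^2\theta^{-1}e^{-\phi}\,dA\le2\int_{\Omega'}|x|^2\omega^2e^{-C_1p}\,dA<\infty.
$$
For a compact set $L\subset\Omega'$, solve $\db\gamma=1_{\Omega'\setminus L}\,\db x$ by \eqref{hor}. As $L$ exhausts $\Omega'$, $\gamma\to0$ in $L^2(e^{-C_2p}dA)$.

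Cramer's rule gives columns $e_1,\dots,e_{k-r}$ with entries in $A_p$ that form a basis of $\ker F$ at each point of $\Omega'$. Hence $1_L\db x=\sum\beta_ie_i$ with bounded, compactly supported $\beta_i$. Their Cauchy transforms $\eta_i$ are bounded and satisfy $\db\eta_i=\beta_i$. The column $h=x-\gamma-\sum\eta_ie_i$ is analytic on $\Omega'$ and lies in $L^2(e^{-Cp}dA)$. It therefore extends across the zeros of $f$, and its entries belong to $A_p$. Finally, $g-Fh=F\gamma\to0$.
\end{proof}

The last lemma produces functions with prescribed singular part.

\begin{lem}\label{real}
Let $D=D_f$. Let $Z$ be a divisor with $0\le Z\le Z_f$, and let $s$ be harmonic on $D$ with $0\le s\le s_D(f)$. Then there is a sequence $g_n$, contained in a single space $A_p^C$, with $\min_nZ_{g_n}=Z$ and $\bigwedge_ns_D(g_n)=s$.
\end{lem}

\begin{proof}
By Proposition~\ref{env} and \eqref{same}, the function
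$$
\psi=V_f+p+(s_D(f)-s)
$$
is subharmonic on $\Omega$ and satisfies $\psi+s\le(c+1)p$ and $s_D(\psi)=s$. Near each $\lambda$ it equals $Z_f(\lambda)\log|z-\lambda|+O(1)$.

Let $z_n$ be dense in $D\cap\{f\ne0\}$. Applying \eqref{ot} with $\phi=2\psi$ and normalizing, we get analytic functions $g_n$ with
$$
\int|g_n|^2e^{-2\psi}(1+|z|^2)^{-2}\,dA\le1,\qquad\log|g_n(z_n)|\ge\psi(z_n)-Cp(z_n).
$$
Thus $Z_{g_n}\ge Z_f$. Inequality \eqref{mean} for $y=|g_n|^2e^{2s}$ gives $\log|g_n|+s\le C_1p$, with $C_1$ independent of $n$. Hence $s_1=\bigwedge s_D(g_n)\ge s$. On the other hand, $\log|g_n|+s_1\le C_1H_D$ by (b). Evaluating at $z_n$ and using continuity, we get $\psi+s_1\le(C+C_1)H_D$. So $s_1\le s$.

It remains to add to the sequence $f$ and the functions $f/(z-\lambda)^{Z_f(\lambda)-Z(\lambda)}$, where $f(\lambda)=0$. Since $\lambda\in D$, their singular parts are at least $s_D(f)$, by (b).
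\end{proof}

\section{Closed ideals}

For a divisor $Z\ge0$ and a tract function $w$ put
$$
I(Z,w)=\{g\in A_p:\ Z_g\ge Z,\ w\prec g\}.
$$
By (a)--(c), this is a closed ideal. For an ideal $I$ we put $s_D(I)=\bigwedge_{g\in I}s_D(g)$.

\begin{theo}\label{main}
Let $p$ be a weight on a domain $\Omega\subset\CC$, let $f\in A_p$ be nonzero, and let $D=D_f$. The map $I\mapsto(Z_I,s_D(I))$ is an order-reversing bijection from the closed ideals containing $f$ onto the pairs $(Z,s)$, where $0\le Z\le Z_f$ is a divisor and $0\le s\le s_D(f)$ is harmonic on $D$. Its inverse is $(Z,s)\mapsto I(Z,s)$. In particular, every nonzero closed ideal of $A_p$ has the form $I(Z,w)$.
\end{theo}

If $\Omega$ is simply connected, then so is each component of $D=\{V_f+p<0\}$, by the maximum principle. After a conformal mapping, $s_D(g)$ is the Poisson integral of the singular measure of $g$. This gives the formulation in the introduction.

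We prove Theorem~\ref{main} together with its vector-valued form. The rank $r$ of a submodule $M\subset A_p^d$ is the largest dimension of the spaces $\{g(z):g\in M\}$. Let $\det(g_1,\dots,g_r)$ denote the determinant formed from the first $r$ coordinates. We order the coordinates so that it does not vanish identically on $M$.

\begin{theo}\label{module}
Let $M\subset A_p^d$ be a closed submodule of rank $r\ge1$, and let $J$ be the closed ideal generated by the determinants of elements of $M$. Then $g\in A_p^d$ belongs to $M$ if and only if $M+A_pg$ has rank $r$ and $\det(g,g_2,\dots,g_r)\in J$ for all $g_2,\dots,g_r\in M$.
\end{theo}

\begin{proof}[Proof of Theorems \ref{main} and \ref{module}]
Fix $g_1,\dots,g_r\in M$ with $f=\det(g_1,\dots,g_r)\ne0$, and let $D=D_f$. Let $Z$ and $s$ be the infima of the divisors and of the singular parts on $D$ of all determinants of elements of $M$. Suppose that $M+A_pg$ has rank $r$ and that all determinants $\det(g,\cdot,\dots,\cdot)$ with the other columns in $M$ lie in $I(Z,s)$. We claim that $g\in M$.

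Extend $g_1,\dots,g_r$ to a sequence in $M$ whose determinants already have the infima $Z$ and $s$. Let $F_k=(g_1,\dots,g_{r+k})$, and let $G_k$ and $x_k$ be as in Lemma~\ref{div}. Put
$$
a_k=\tfrac12\log\det G_kG_k^*,\qquad b_k=\tfrac12\log\det(G_kG_k^*+\tilde g\tilde g^*).
$$
Then $e^{2(b_k-a_k)}=1+|x_k|^2$, which decreases with $k$. By the Cauchy--Binet formula, $e^{2a_k}$ and $e^{2b_k}$ are the sums of the squared moduli of the maximal minors of $G_k$ and of $(G_k,\tilde g)$. So $a_1\ge\log|f|$ and $\ell=0$. By (c), $s_D(a_k)\downarrow s$ and $s_D(b_k)\ge s$. Hence Theorem~\ref{app} applies and gives functions $\psi_j$.

Apply Lemma~\ref{mult} to $\Psi_j=2\psi_j+2\Phi_j(cp,\log|f|)$. For suitable $k$ and $C$, depending on $j$, we have
$$
e^{-\Psi_j}\ge|x_k|^2(1+|\log|f||)^2e^{-Cp}.
$$
Thus each $h_ng$ satisfies the hypothesis of Lemma~\ref{div} for some $F_k$, so $h_ng\in M$. Since $h_n\to1$, the claim follows.

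As $J\subset I(Z,s)$, this proves the nontrivial part of Theorem~\ref{module}. For $d=1$ it gives $I=I(Z_I,s_D(I))$. By Lemma~\ref{real}, the invariants of $I(Z,s)$ are exactly $Z$ and $s$.
\end{proof}

For local ideals, two-generator theorems are known in various algebras \cite{Kh}. Here locality is not needed.

\begin{cor}
If $I$ is a closed ideal and $0\ne f\in I$, then $I$ is the closure of $fA_p+gA_p$ for some $g$.
\end{cor}

\begin{proof}
Write $I=I(Z,s)$ on $D=D_f$, and take $g_n$ from Lemma~\ref{real}, scaled so that $\sum\|g_n\|_C<\infty$. Let $g=\sum\epsilon_ng_n$, with independent standard complex Gaussian coefficients. Almost surely $\min(Z_f,Z_g)=Z$. The function $\sigma=s_D(f)\wedge s_D(g)\ge s$ is upper semicontinuous in $g$, and
$$
\log|g|+\sigma\le CH_D+\log\|g\|_C.
$$
Taking expectations gives $\log|g_n|+\mathbb E\sigma\le CH_D+O(1)$ for each $n$. Since $\mathbb E\sigma\le s_D(f)$ is singular, (b) gives $\mathbb E\sigma\le s$. So $\sigma=s$ almost surely, and Theorem~\ref{main} applies.
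\end{proof}

\subsection{Weights of finite order in the plane}

Let $\Omega=\CC$ and $M(r)=\max_{|z|=r}p(z)$. The lower order of $p$ is $\rho=\liminf_{r\to\infty}\log M(r)/\log r$.

\begin{theo}\label{entire}
Suppose that $\rho<\infty$. There are an integer $N\le\rho$ and maps $\tau_1,\dots,\tau_N$ from $A_p\setminus\{0\}$ to $[0,\infty)$, with $\tau_j(fg)=\tau_j(f)+\tau_j(g)$, such that the nonzero closed ideals are exactly the sets
$$
\{0\}\cup\{g:\ Z_g\ge Z,\ \tau_j(g)\ge t_j\text{ for }1\le j\le N\}.
$$
Here $t\in[0,\infty)^N$ is arbitrary, and $Z\ge0$ is any divisor dominated by that of a nonzero element of $A_p$. Different pairs $(Z,t)$ give different ideals. In particular, all closed ideals are local if $\rho<1$.
\end{theo}

\begin{proof}
We use the subharmonic Denjoy--Carleman--Ahlfors theorem \cite[Chapter 8]{Hay}: if $n\ge2$ nonzero, non-negative subharmonic functions on $\CC$ are positive on disjoint sets, then the maximum of their sum on $|z|=r$ is at least $\varepsilon r^{n/2}$ for some $\varepsilon>0$ and all large $r$.

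Fix $f\ne0$ and write $V=V_f$, $D=D_f$, $s=s_D(f)$. The circular means of $V$ increase, so those of $V^-$ are $O(M(r))$. Since $s\le V^-$ is subharmonic, $\max_{|z|=r/2}s=O(M(r))$.

Suppose that $s=s_1+\dots+s_n$, with nonzero terms and $s_i\wedge s_j=0$ for $i\ne j$. The functions $y_j=(2s_j-s-H_D)^+$ are nonzero, subharmonic on $\CC$, and positive on disjoint sets. Hence $n\le\max(1,2\rho)$. So, after conformal mappings $\varphi$ of $\DD$ onto the components of $D$, the function $s$ is represented by finitely many atoms. From now on, let the $s_j$ correspond to these atoms $\xi_j$, and suppose that $n\ge1$.

We show that $n\le\rho$. Let $X=V+2p$. By Proposition~\ref{env}(ii), $X<0$ wherever some $y_j$ is positive. Along the image $\Gamma_j$ of the radius ending at $\xi_j$ we have $y_j\to\infty$, so $\Gamma_j$ tends to infinity. The tails of these curves divide the exterior of a large disk $B$ into $n$ regions, and $X<0$ on the tails.

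We claim that $X$ is unbounded above in each region. For $n=1$ this is clear, since otherwise the subharmonic function $V+p=X-p$ would tend to $-\infty$. Let $n\ge2$, and suppose that $X$ is bounded above in one region. Then $V+p<0$ on the distant part of its closure. So one component of $D$ contains the closure in $\CC$ of a region bounded by two of the tails and an arc joining them. The preimage of this region is one side of a crosscut of $\DD$ with distinct ends, and $\varphi$ tends to infinity on an arc of $\TT$. This is impossible, since $H_D\circ\varphi\ge p\circ\varphi$ has finite radial limits almost everywhere.

Let $T=\max_{\bar B}X^+$. The restrictions of $(X-T)^+$ to the $n$ regions, together with the $y_j$, are $2n$ nonzero subharmonic functions, positive on disjoint sets. Therefore $n\le\rho$.

Now choose $f_0$ with the largest number $N$ of atoms, and write $s_{D_{f_0}}(f_0)=w_1+\dots+w_N$ accordingly. Put $\tau_j(g)=\max\{t:tw_j\prec g\}$. This is the normalized mass of $s_{D_{f_0}}(g)$ at the $j$-th atom, so it is additive, and $\tau_j(f_0)=1$.

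Let $f\ne0$ be a multiple of $f_0$, and let $\hat w_j\ne0$ be given on $D_f$ by Lemma~\ref{hat}. If $i\ne j$, then by Theorem~\ref{main} for $f_0$ no proper closed ideal contains both $I(0,w_i)$ and $I(0,w_j)$. Hence $\hat w_i\wedge\hat w_j=0$. By the maximality of $N$, the non-negative harmonic minorants of $s_{D_f}(f)$ are exactly the sums $\sum t_j\hat w_j$ with $0\le t_j\le\tau_j(f)$. Such a sum is dominated by $s_{D_f}(g)$ if and only if $\tau_j(g)\ge t_j$ for all $j$.

Theorem~\ref{main} now gives the required bijection for the ideals containing $f$. Every nonzero ideal contains such an $f$. Any two pairs $(Z,t)$ are dominated by the data of a single function $f=f_1f_0^n$. This completes the proof.
\end{proof}

\subsection{Radial weights in the disk}

Let $\Lambda\ge1$ be convex and non-increasing on $(0,1]$, with
\begin{equation}\label{doub}
\log(1/t)\le C\Lambda(t),\qquad\Lambda(t/2)\le C\Lambda(t).
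\end{equation}
Then $p(z)=\Lambda(1-|z|)$ is a weight and $A_p=\AL$. Examples are $\log^\gamma(e/t)$ with $\gamma\ge1$, and $t^{-\alpha}$ with $\alpha>0$.

\begin{defi}
A closed set $E\subset\TT$ belongs to $\cK$ if there is a measurable function $t:\TT\to(0,1]$ such that
$$
\int_\TT\Lambda(t(\zeta))\,dm(\zeta)<\infty,\qquad\sup_{\xi\in E}\int_\TT\frac{t(\zeta)}{|\zeta-\xi|^2}\,dm(\zeta)<\infty.
$$
A $\Lambda$-singular measure is the limit of an increasing sequence of finite positive measures, each carried by a set in $\cK$.
\end{defi}

The class $\cK$ is stable under finite unions. Its members have length zero, as one sees at a density point of $E\cap\{t>\varepsilon\}$. On half of each complementary arc $J$ we have $t\le C|J|$, so $\sum|J|\Lambda(|J|)<\infty$. For the majorants of \cite{Ha} these two properties characterize $\cK$: take $t=\dist(\zeta,E)^2/4$. Example~\ref{cantor} shows that they do not in general.

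Let $S_\nu$ be the singular inner function with $|S_\nu|=e^{-P[\nu]}$.

\begin{theo}\label{radial}
Let $\Lambda$ satisfy \eqref{doub}. Every nonzero closed $z$-invariant subspace of $\AL$ has the form
\begin{equation}\label{form}
\{g\in\AL:Z_g\ge Z\}\cap\bigcap_\nu\,[S_\nu]
\end{equation}
for a unique divisor $Z\ge0$ and a unique $\Lambda$-singular measure $\sigma$, where $\nu$ runs over the finite positive measures $\nu\le\sigma$ carried by sets in $\cK$. For such $\nu$, we have $g\in[S_\nu]$ if and only if $gO/S_\nu\in\AL$ for some bounded outer function $O$. Non-local closed ideals exist if and only if \eqref{nik} holds.
\end{theo}

We need four lemmas. The first two translate between measures and tract functions.

\begin{lem}\label{r1}
Let $\nu$ be a finite positive measure on a set $E\in\cK$. There is a non-negative $\kappa\in L^1(\TT)$ such that $w_\nu=(P[\nu]-P[\kappa])^+$ is a tract function and
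$$
[S_\nu]=I(0,w_\nu)=\{g\in A_p:\ gO/S_\nu\in A_p\text{ for some bounded outer }O\}.
$$
\end{lem}

\begin{proof}
Let $Q(\zeta)=\int|\zeta-\xi|^{-2}d\nu(\xi)$ and $\kappa=C(\Lambda(t)+tQ)\in L^1(\TT)$. Let $\zeta\in\TT$ satisfy $|\zeta-z|\le2(1-|z|)$. If $t(\zeta)\le1-|z|$, then $p(z)\le\Lambda(t(\zeta))$. Otherwise $P[\nu](z)\le18\,t(\zeta)Q(\zeta)$. For a suitable $C$ it follows that $\min(P[\nu],p)\le P[\kappa]$. Thus $p\le P[\kappa]$ on $\{w_\nu>0\}$, and $w_\nu$ is a tract function.

Clearly $[S_\nu]\subset I(0,w_\nu)$. If $w_\nu\prec g$, then (b) gives $\log|g|+P[\nu]\le CP[\kappa]+Cp$ on $\DD$, which provides $O$. Finally, let $gO/S_\nu\in A_p$, and let $O_n$ be outer with boundary modulus $\min(1,n|O|)$ and $O_n(0)>0$. Then $gO_n\in S_\nu A_p$ and $gO_n\to g$.
\end{proof}

\begin{lem}\label{r2}
Let $w$ be a tract function with least harmonic majorant $P[\mu]$ in $\DD$. If $\nu_n\uparrow\mu$ and each $\nu_n$ is carried by a set in $\cK$, then $I(0,w)=\bigcap_n[S_{\nu_n}]$.
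\end{lem}

\begin{proof}
The tract functions $y_n=(w-P[\mu-\nu_n])^+$ increase to $w$, and $y_n\le P[\nu_n]$. If $g\in\bigcap[S_{\nu_n}]$, then $y_n\prec g$ for all $n$, and $w\prec g$ by Lemma~\ref{tract}.

Conversely, let $w\prec g$. Let $\kappa_n$ correspond to $\nu_n$, and put $y=(y_n-P[\kappa_n])^+$ and $U=\{w_{\nu_n}>0\}$. Then $y\prec g$ and $y\le w_{\nu_n}\le y+\Pi$, where $\Pi=P[\mu]-w$ is a potential in $\DD$. By Lemma~\ref{tract}, $y\le s_U(g)$. So the subharmonic function $(w_{\nu_n}-s_U(g))^+$ is dominated by $\Pi$, and vanishes.
\end{proof}

We use three facts about minimal thinness at a point $\xi\in\TT$.
\begin{enumerate}
\item[(M1)] Let $y$ be a potential, or the Poisson integral of a positive measure singular to $\mu$. Then for $\mu$-almost every $\xi$ all the sets $\{y\ge\varepsilon P[\mu]\}$ are minimally thin at $\xi$ (Fatou--Na\"im--Doob \cite[Chapter 9]{AG}).
\item[(M2)] If a measurable set $B$ is minimally thin at $\xi$, then $\int_B|z-\xi|^{-2}dA<\infty$ (Dahlberg \cite{Da}).
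\item[(M3)] Let $U\subset\DD$ be a domain whose complement is minimally thin at $\xi$, and let $G$ be its Green function with a fixed pole, extended by zero. Then $\{G\le\varepsilon(1-|z|)\}$ is minimally thin at $\xi$ for small $\varepsilon$. This is Na\"im's criterion \cite[Chapter 9]{AG} applied to the potential $G_\DD-G$.
\end{enumerate}
We also use a theorem from \cite{GKMR}. An analytic map $\varphi:\DD\to\DD$ has a finite angular derivative at $\xi$ if and only if
\begin{equation}\label{ang}
\int_0^1\frac{1-\delta(r\xi)}{1-r}\,dr<\infty,\qquad\text{where }\delta(z)=\frac{(1-|z|^2)|\varphi'(z)|}{1-|\varphi(z)|^2}.
\end{equation}

\begin{lem}\label{r3}
Let $U$ be a component of $D_f$, and let $s$ be harmonic on $U$ with $0\le s\le s_U(f)$. Then $s$ is an increasing limit of non-negative harmonic functions on $U$, each of which has a harmonic majorant in $\DD$.
\end{lem}

\begin{proof}
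Let $\varphi:\DD\to U$ be conformal, write $s\circ\varphi=P[\mu]$, and put $B=\{\delta<1/2\}$. If $z\in B$, then the Schwarz lemma for $\varphi^{-1}$ gives a point $\zeta\in\DD\cap\partial U$ at pseudohyperbolic distance less than $1/2$ from $\varphi(z)$.

The subharmonic function $W=V_f+p$ vanishes at $\zeta$. So its negative part has mean at most that of its positive part on the pseudohyperbolic circle of radius $3/4$ about $\zeta$, for harmonic measure at $\zeta$. By \eqref{doub} this mean is at most $Cp(\zeta)$. Since $s\le W^-$ is subharmonic on $\DD$, we get $s(\varphi(z))\le Cp(\varphi(z))$. Thus $P[\mu]\le CH_U\circ\varphi$ on $B$. The measure $\mu$ is singular and $H_U\circ\varphi$ is quasi-bounded. By (M1) and (M2),
\begin{equation}\label{bad}
\int_B|z-\xi|^{-2}\,dA<\infty\quad\text{for $\mu$-almost every }\xi.
\end{equation}

Let $L=(1-|z|^2)^2\partial\db$ be the hyperbolic Laplacian. A direct computation gives $L\log\delta^{-2}=2(1-\delta^2)$. Hence $\eta=\delta^{-2}-1$ satisfies $L\eta\ge2\eta$, and $B=\{\eta>3\}$. Let $\chi$ be smooth and non-decreasing, with $\chi(x)=x$ for $x\le3$, and constant for $x\ge4$. By Koebe's theorem, $(1-|z|)|\nabla\log\delta|$ is bounded. Therefore
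$$
(2-L)\chi(\eta)\le C1_B .
$$
The function $(1+|z|^2)/(1-|z|^2)$ is annihilated by $2-L$ and tends to infinity. So the maximum principle applies to the bounded function $\chi(\eta)$ and gives
$$
1-\delta(z)\le\chi(\eta(z))\le C\int_B\mathcal G(z,\zeta)\frac{dA(\zeta)}{(1-|\zeta|^2)^2},
$$
where $\mathcal G$ is the Green function of $2-L$. It has a logarithmic pole and is $O(e^{-2d})$ at large hyperbolic distance $d$. Integration along the radius gives
$$
\int_0^1\mathcal G(r\xi,\zeta)\frac{dr}{1-r}\le C\frac{(1-|\zeta|)^2}{|\zeta-\xi|^2}.
$$
So \eqref{bad} implies \eqref{ang}, and $|\varphi'(\xi)|<\infty$ for $\mu$-almost every $\xi$.

Let $\mu_n$ be the restriction of $\mu$ to $\{|\varphi'|\le n\}$. By Julia's lemma, $P[\mu_n]\le nP[\varphi_*\mu_n]\circ\varphi$. The functions $P[\mu_n]\circ\varphi^{-1}$ are as required.
\end{proof}

\begin{lem}\label{r4}
Let $w$ be a tract function with least harmonic majorant $P[\mu]$ in $\DD$, and suppose that $U=\{w>0\}$ is a simply connected domain. Then $\mu$ is carried by a countable union of sets in $\cK$.
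\end{lem}

\begin{proof}
The potential $P[\mu]-w$ equals $P[\mu]$ outside $U$. By (M1), $\DD\setminus U$ is minimally thin at $\mu$-almost every $\xi$. Let $G$ be as in (M3), and put $B_\varepsilon=\{G\le\varepsilon(1-|z|)\}$. Let $\mathcal J_\varepsilon$ be the family of dyadic arcs $J$ whose box $\{r\zeta:\zeta\in J,\ |J|/2<1-r\le|J|\}$ meets $B_\varepsilon$.

Near $\TT$ we have $G\le C(1-|z|)$. Since $U$ is simply connected, Beurling's projection theorem and the interior gradient estimate show that $G/(1-|z|)$ is uniformly continuous there in the hyperbolic metric. So $B_{2\varepsilon}$ contains a hyperbolic disk of fixed radius about each point of $B_\varepsilon$ close to $\TT$. By (M3) and (M2), for $\mu$-almost every $\xi$ and all small $\varepsilon$,
\begin{equation}\label{sum}
\sum_{J\in\mathcal J_\varepsilon}\frac{|J|^2}{(|J|+\dist(\xi,J))^2}<\infty.
\end{equation}

Let $t_{\varepsilon,n}(\zeta)$ be the largest length $|J|\le2^{-n}$ of an arc $J\in\mathcal J_\varepsilon$ containing $\zeta$, or $0$ if there is none. Only finitely many arcs in \eqref{sum} have $\dist(\xi,J)\le|J|$. Hence $\int t_{\varepsilon,n}(\zeta)|\zeta-\xi|^{-2}dm(\zeta)<\infty$ for large $n$.

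On the other hand, $\int G\,\Delta p<\infty$, because $U$ is admissible. We have $\Delta p\ge\Lambda''(1-r)$, and $G(r\zeta)>\varepsilon(1-r)$ when $t_{\varepsilon,n}(\zeta)<1-r\le2^{-n}$. By Taylor's formula,
$$
\int_\TT\Lambda(t_{\varepsilon,n})\,dm\le C+\int_\TT\int_{(t_{\varepsilon,n}(\zeta),\,2^{-n}]}x\,\Lambda''(dx)\,dm(\zeta)<\infty.
$$
In particular $t_{\varepsilon,n}>0$ almost everywhere. The closed sets $\{\xi:\int t_{1/j,n}(\zeta)|\zeta-\xi|^{-2}dm(\zeta)\le l\}$, with $j,n,l\in\mathbb N$, belong to $\cK$, and their union carries $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{radial}]
Let $\nu_n\uparrow\sigma$, with each $\nu_n$ finite and carried by a set in $\cK$, and let $\nu\le\sigma$ be another such measure. The least harmonic majorant of $w_\nu$ is $P[\nu]$, so Lemma~\ref{r2} gives
$$
[S_\nu]=\bigcap_n[S_{\nu\wedge\nu_n}]\supset\bigcap_n[S_{\nu_n}].
$$
Thus it is enough to intersect over the $\nu_n$ in \eqref{form}.

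\emph{Existence.} By Theorem~\ref{main}, a nonzero closed ideal has the form $I(Z,s)$ with $s\le s_{D_f}(f)$. By Lemma~\ref{r3} there are tract functions $s_n\uparrow s$, each living on finitely many components of $D_f$, with least harmonic majorants $P[\mu_n]$ in $\DD$. The measures $\mu_n$ increase. By Lemma~\ref{r4}, they are all carried by the union of an increasing sequence $E_j\in\cK$. By Lemma~\ref{r2},
$$
I(0,s)=\bigcap_nI(0,s_n)=\bigcap_{n,j}[S_{\mu_n|E_j}]=\bigcap_n[S_{\mu_n|E_n}].
$$
So we may take $\sigma=\lim\mu_n|E_n$.

\emph{Uniqueness.} Let $I\ne\{0\}$ be given by \eqref{form}. Take $0\ne f\in I$ and $D=D_f$. Whenever $\nu$ is carried by a set in $\cK$ and $f\in[S_\nu]$, Lemma~\ref{hat} gives a function $\hat w_\nu$ on $D$. By its construction,
$$
P[\nu]-(c+2)P[\kappa]\le\hat w_\nu\le P[\nu]\quad\text{on }\DD.
$$
We have $I=I(Z,s)$ with $s=\bigvee\hat w_{\nu_n}$. By Theorem~\ref{main}, $Z=Z_I$ and $s=s_D(I)$.

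If $I\subset[S_\nu]$, then $\hat w_\nu\le s$. So $\hat w_\nu$ is the increasing limit of the functions $\hat w_\nu\wedge(\hat w_{\nu_1}\vee\dots\vee\hat w_{\nu_n})$. These are subharmonic in $\DD$ and lie below $P[\nu]$ and $P[\nu_n]$, hence below $P[\nu\wedge\sigma]$. Therefore $\nu\le\nu\wedge\sigma+(c+2)\kappa m$, and $\nu\le\sigma$ because $\nu$ is singular. Thus $\sigma$ is the supremum of the measures $\nu$, carried by sets in $\cK$, with $I\subset[S_\nu]$.

\emph{Locality.} By what we have proved, non-local ideals exist if and only if $\cK$ contains a non-empty set, that is, if and only if $\{1\}\in\cK$. This means that $\inf_t(\Lambda(t)+t/x^2)$ is integrable near $x=0$. Let $t(x)$ be the inverse of the function $x(t)=\sqrt{t/\Lambda(t)}$. The infimum lies between $t(x)/x^2$ and $2t(x)/x^2$. By Fubini's theorem, $\int_0t(x)x^{-2}dx$ converges if and only if $\int_0dt/x(t)$ does, which is \eqref{nik}.
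\end{proof}

We end with two examples. The first shows that the bound in Theorem~\ref{entire} is attained.

\begin{example}
For $p(z)=\log(e+|z|^2)+(\re z^n)^+$ we have $N=\rho=n$.
\end{example}

\noindent\emph{Construction.} The set $\{\re z^n<0\}$ consists of $n$ sectors $U_j$. They are admissible, since $p\le C+2\log|1-z^n|$ on them. The functions $w_j=-1_{U_j}\re z^n$ are tract functions. The ideals $I(0,w_j)$ are proper and contain $e^{z^n}$, so they have no zeros. Let $f_j$ be the primitive of $e^{z^n}$ that tends to $0$ along the bisector of $U_j$. Then $f_j\in A_p$ and $|f_j|\le C|e^{z^n}|$ on $U_j$, so $f_j\in I(0,w_j)$. For $i\ne j$, the difference $f_i-f_j$ is a nonzero constant. Hence the $n$ ideals correspond to nonzero vectors $t$ with disjoint supports, and $N\ge n$.\hfill$\Box$

\medskip
The second example shows that $\cK$ cannot be replaced by the sets of finite entropy in Theorem~\ref{radial}. For similar failures of entropy conditions at power scales, see \cite{IN,FH}.

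\begin{example}\label{cantor}
Let $\Lambda(t)=t^{-\alpha}$, $0<\alpha<1$. There is a closed set $E$ of length zero, with $\sum|J|\Lambda(|J|)<\infty$ over its complementary arcs, that is not a countable union of sets in $\cK$.
\end{example}

\noindent\emph{Construction.} Let $E$ be the symmetric Cantor set whose $n$-th generation consists of $2^n$ arcs of length $L_n$, where $2^nL_n^{1-\alpha}=n^{-1-\alpha}$. Its entropy is comparable to $\sum n^{-1-\alpha}$, hence finite. Let $\nu$ be its natural probability measure.

Suppose that $\nu(F)=2\varepsilon>0$ for some $F\in\cK$, and put $Q(\zeta)=\int_F|\zeta-\xi|^{-2}d\nu(\xi)$. Then $t^{-\alpha}+tQ$ is integrable for some function $t$, and so is the smaller function $Q^{\alpha/(1+\alpha)}$. At least $\varepsilon2^n$ arcs of generation $n$ carry mass at least $\varepsilon2^{-n}$ in $F$. On their central gaps, whose lengths are comparable to $L_n$, we have $Q\ge C^{-1}2^{-n}L_n^{-2}$. Therefore
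$$
C\int_\TT Q^{\alpha/(1+\alpha)}\,dm\ge\sum_n\bigl(2^nL_n^{1-\alpha}\bigr)^{1/(1+\alpha)}=\sum_n\frac1n=\infty.
$$
This contradiction shows that $\nu$ vanishes on every set in $\cK$.\hfill$\Box$

\end{document}
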